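# Distinct solid bodies with the same exterior potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** The exterior inverse problem of potential theory asks whether two solid domains must coincide if their Newtonian potentials agree everywhere outside their union. We show that the answer is no in every dimension $d\ge2$. Arbitrarily many distinct domains, diffeomorphic to a ball and with real-analytic boundaries, can satisfy the same finite quadrature identity with equal positive weights. In the plane, distinct univalent polynomials can have the same harmonic moments. If one singular boundary point is allowed, a continuum of solid domains can have the same exterior potential.

## 1. The problem and the results

Let $\kappa$ be the Newtonian kernel in $\mathbb R^d$ (logarithmic if $d=2$), normalized by $-\Delta\kappa=\delta_0$. Put $U^\mu=\kappa*\mu$ and $U^\Omega=\kappa*\chi_\Omega$. A bounded domain is *solid* if its exterior $\mathbb R^d\setminus\overline\Omega$ is connected and has boundary $\partial\Omega$. We write $\Omega\in Q(\mu)$ if $\mu$ is a real distribution with compact support in $\Omega$ and $U^\Omega=U^\mu$ on $\Omega^c$. Then $\Omega$ is called a *quadrature domain* for $\mu$.

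**Problem A.** If $\Omega_1,\Omega_2$ are solid and $U^{\Omega_1}=U^{\Omega_2}$ on $(\Omega_1\cup\Omega_2)^c$, must $\Omega_1=\Omega_2$?

**Problem B.** Does each class $Q(\mu)$ contain at most one solid domain?

Problem A is the exterior inverse problem of potential theory; see [Z, Gu, GS]. Problem B is studied in [Gu] and is question (Q) of [AHT]. Graven and Makarov [GM] and Graven [Gr] record the conjecture that a simply connected planar quadrature domain is determined by its finite quadrature identity, up to conformal radius.

**Previous results.** Uniqueness in Problem A is known in the following cases:

- Both domains are star-shaped about a common point (Novikov [N]).
- Their intersection is convex (Shahgholian [Sh]).
- One of them is convex (Gardiner and Sjödin [GS]).

In Problem B, uniqueness holds if $\mu$ has a solid quadrature domain for subharmonic functions (Sakai [S2]; see also [Gu]). The moment map is locally injective on normalized polynomials of a given degree that are locally univalent on the closed disc; see [KT, T].

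In the other direction, a ball and a concentric shell of equal volume have the same potential near infinity, but the shell is not solid. Sakai [S1] constructed two Jordan domains with the same harmonic moments, and Begehr and Chen [BC] extended his example to $\mathbb R^d$. These examples give equality of the potentials only on the unbounded component of the complement of the union. They leave both problems open.

**New results.** We answer both problems negatively. Fix $\alpha\in(0,1)$. A *body* is a bounded domain with $C^{2,\alpha}$ boundary and connected exterior. It is *smooth* or *analytic* if its boundary is $C^\infty$ or real-analytic. Every body is solid.

**Theorem 1.** *Let $d\ge2$, $m\ge2$, $\varepsilon>0$, and let $\Omega\subset\mathbb R^d$ be a smooth body, for example a ball. There are distinct analytic bodies $\Omega_1,\dots,\Omega_m$, distinct points $x_1,\dots,x_n\in\bigcap_j\Omega_j$ and $c>0$ such that*
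$$\int_{\Omega_j}h\,dx=c\sum_{k=1}^n h(x_k)$$
*for every $j$ and every integrable harmonic function $h$ on $\Omega_j$. In particular, $U^{\Omega_i}=U^{\Omega_j}$ on $(\Omega_i\cup\Omega_j)^c$.*

*Each $\Omega_j$ is the image of $\Omega$ under a diffeomorphism of $\mathbb R^d$ moving points by less than $\varepsilon$. The union and the intersection of any nonempty subfamily are images of $\Omega$ under homeomorphisms of $\mathbb R^d$.*

**Theorem 2.** *For every $m\ge2$ there are distinct polynomials $\varphi_1,\dots,\varphi_m$ of the same degree, univalent near $\overline{\mathbb D}$, with $\varphi_j(0)=0$ and $\varphi_j'(0)>0$, such that the moments*
$$\int_{\varphi_j(\mathbb D)}z^k\,dA,\qquad k=0,1,2,\dots,$$
*do not depend on $j$. Their images satisfy the same one-point quadrature identity. For $m=2$ one can also have $\varphi_1'(0)=\varphi_2'(0)$.*

Thus the conjecture recorded in [GM, Gr] fails, even with a single node and equal conformal radii at that node.

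**Theorem 3.** *Let $d\ge2$ and let $\Omega\subset\mathbb R^d$ be a smooth body. There are distinct solid domains $\Omega_\sigma$, $\sigma\in\{0,1\}^{\mathbb N}$, such that*
$$U^{\Omega_\sigma}=U^{\Omega_\tau}\quad\text{on }(\Omega_\sigma\cup\Omega_\tau)^c\quad\text{for all }\sigma,\tau.$$
*Each $\Omega_\sigma$ is the image of $\Omega$ under a homeomorphism of $\mathbb R^d$, and its boundary is real-analytic outside one point.*

The proofs give no explicit bound for the number of nodes or for the degree.

**Method.** The guiding idea comes from the construction of Nevanlinna domains by Belov, Borichev and Fedorovskiy [BBF], who build on needles introduced by Mazalov. A thin needle changes the geometry of a domain substantially, while its effect on the analytic data elsewhere is arbitrarily small. Needles can therefore be added while an exact boundary identity is maintained, and the operation can be iterated along a binary tree.

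We point the needles inward. Start with bodies that have small cavities and whose outer boundaries cross. Open each cavity by a needle that emerges where its body lies strictly beneath all the others. Each needle is then compactly contained in all the other bodies. Those bodies can reproduce its effect on the potential by a small motion of their outer boundaries, and a fixed point argument makes all the corrections simultaneously. Iterating along a binary tree, as in [BBF], gives Theorem 3. We use diffeomorphisms in place of the rational needles of [BBF], so the construction works in every dimension.

## 2. Preliminaries

Besides Schauder estimates, Hopf's lemma and Schauder's fixed point theorem, we use three standard facts.

**(F1) Single layers** (see [M]). Let $\Omega$ be a smooth body with outer normal $N$. If $\phi\in C^{k,\alpha}(\partial\Omega)$, then $S\phi=\kappa*(\phi\,dS)$ is continuous and is $C^{k+1,\alpha}$ up to $\partial\Omega$ from each side. Its exterior and interior normal derivatives are $\partial_N^\pm S\phi=\mp\frac12\phi+K'\phi$, where $K'$ is compact on $C^{k,\alpha}(\partial\Omega)$. Since $\partial_lU^\Omega=-SN_l$, the restriction of $U^\Omega$ to $\Omega^c$ extends to a smooth function on $\mathbb R^d$.

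**(F2) Analyticity** [KN]. Suppose that near a boundary point, $\partial\Omega$ is $C^1$, $u$ is $C^2$ up to the boundary, $\Delta u=1$ in $\Omega$, and $u=|\nabla u|=0$ on $\partial\Omega$. Then $\partial\Omega$ is real-analytic near that point.

**(F3) Moving points.** Let $O\subset\mathbb R^d$, $d\ge2$, be open and connected. Any ordered $k$-tuple of distinct points of $O$ can be sent to any other by a smooth diffeomorphism compactly supported in $O$, that is, equal to the identity off a compact subset of $O$.

**Nearby bodies.** Let $\Omega$ be smooth. Let $s$ be the signed distance to $\partial\Omega$, negative inside, and let $\pi$ be the nearest point projection. A *collar* is a closed tubular neighbourhood $V=\{|s|\le s_0\}$. Fix $\vartheta\in C_c^\infty(-s_0,s_0)$ equal to $1$ near $0$, and put
$$\Psi_\rho=\mathrm{id}+\vartheta(s)\,(\rho N)\circ\pi,\qquad \Omega[\rho]=\Psi_\rho(\Omega).$$
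For small continuous $\rho$ on $\partial\Omega$, the map $\Psi_\rho$ is a homeomorphism of $\mathbb R^d$, and
$$\Omega[\rho]\cap\Omega[\rho']=\Omega[\min(\rho,\rho')],\qquad \Omega[\rho]\cup\Omega[\rho']=\Omega[\max(\rho,\rho')].\tag{1}$$

A body is *close* to $\Omega$ if it equals $\Omega[\rho]$ with $\rho$ small in $C^{2,\alpha}$. Equivalently, it is the image of $\Omega$ under a diffeomorphism that is $C^{2,\alpha}$-close to the identity. The corresponding convergence is preserved by any fixed compactly supported smooth diffeomorphism. For compact $K$, the relations $K\subset\Omega$, $K\cap\overline\Omega=\emptyset$ and $K\cap\overline\Omega\subset\Omega'$ persist when the bodies are replaced by sufficiently close ones.

**Cut-offs.** For a bounded open set $I$, let $0\le\theta_\delta\le1$ be smooth, supported in $\{\operatorname{dist}(\cdot,I^c)\ge\delta\}$ and equal to $1$ on $\{\operatorname{dist}(\cdot,I^c)\ge3\delta\}$, with $|\nabla^k\theta_\delta|\le C_k\delta^{-k}$.

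**Bodies in $Q(\mu)$.** Let $\Omega\in Q(\mu)$ be a body and put $u=U^\mu-U^\Omega$. Then $u=|\nabla u|=0$ on $\Omega^c$, and $\Delta u=1$ in $\Omega\setminus\operatorname{supp}\mu$. By Schauder estimates, $u$ is $C^{2,\alpha}$ up to $\partial\Omega$ from inside. Hence **$\Omega$ is analytic**, by (F2). The inner Hessian of $u$ on $\partial\Omega$ is $N\otimes N$, so near the boundary
$$u(x)=\tfrac12r^2+O(r^{2+\alpha}),\qquad r=\operatorname{dist}(x,\Omega^c).\tag{2}$$
This estimate is local. On a compact subset of a fixed open set missing $\operatorname{supp}\mu$, its constants depend only on $\sup|u|$ and the $C^{2,\alpha}$ character of $\partial\Omega$ in that open set.

Moreover,
$$\int_\Omega h\,dx=\langle\mu,h\rangle\quad\text{for every integrable harmonic }h\text{ on }\Omega.\tag{3}$$
Indeed, take $I=\Omega$. For small $\delta$,
$$\Delta(\theta_\delta u)=\theta_\delta-\mu+(2\nabla\theta_\delta\cdot\nabla u+u\Delta\theta_\delta).$$
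The last term is uniformly bounded and supported within $3\delta$ of $\partial\Omega$. Pair with $h$ and let $\delta\to0$.

## 3. Small changes of the exterior potential

Local solvability of the inverse problem is classical; see [I]. We prove a version that also applies at non-analytic boundaries. Let $P(a,\xi)$ denote the Poisson kernel of $\Omega$.

**Lemma 4.** *Let $\Omega$ be a smooth body with collar $V$. Let $\lambda$ be a distribution supported in $\overline\Omega$, smooth near $V$, with $U^\lambda=U^\Omega$ on $\Omega^c$. There is a $C^1$ map $h\mapsto\rho(h)$ from a neighbourhood of $0$ in $C^6(V)$ to $C^{2,\alpha}(\partial\Omega)$, with $\rho(0)=0$, having the following properties.*

1. *Let $\nu$ be a compactly supported distribution, smooth near $V$, such that $h=U^\nu|_V$ lies in this neighbourhood. If $\operatorname{supp}(\lambda+\nu)\subset\Omega[\rho(h)]$, then $\Omega[\rho(h)]\in Q(\lambda+\nu)$.*
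2. *$D\rho(0)[\kappa(\cdot-a)]=P(a,\cdot)$ for $a\in\Omega\setminus V$.*

*Proof.* We first record a uniqueness statement.

(U) Let $v$ be harmonic outside a body and $C^1$ up to its boundary, with $v=c\kappa+o(1)$ at infinity. If the derivative of $v$ along a transversal vector field vanishes on the boundary, then $v=0$.

Indeed, $v$ tends to $0$, $+\infty$ or $-\infty$ at infinity. If $v\not\equiv0$, it is therefore nonconstant and attains a global maximum or minimum, necessarily on the boundary. There its tangential derivatives vanish, while its normal derivative does not, by Hopf's lemma. This contradicts the hypothesis.

For $\xi\in\partial\Omega$ define
$$F(\rho,h)(\xi)=N(\xi)\cdot\nabla\big(U^{\Omega[\rho]}-U^\lambda-h\big)(\Psi_\rho(\xi)).$$
Then $F(0,0)=0$. We claim that $F$ is $C^1$ near $(0,0)$ as a map $C^{2,\alpha}(\partial\Omega)\times C^6(V)\to C^{2,\alpha}(\partial\Omega)$. For the terms containing $U^\lambda$ and $h$, this follows from Taylor's formula, since their gradients are $C^5$.

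For the remaining term, fix a large ball $\mathbb B\supset\overline\Omega\cup V$. Let $\mathcal X$ consist of the continuous functions on $\overline{\mathbb B}$ that are $C^{2,\alpha}$ on both $\overline\Omega$ and $\overline{\mathbb B}\setminus\Omega$. For $v\in\mathcal X$ put $\tilde v=v\circ\Psi_\rho^{-1}$. Let $\mathcal L_\rho v$ consist of the following data, all pulled back by $\Psi_\rho$: the Laplacians of $\tilde v$ on the two sides of $\partial\Omega[\rho]$, the jump of its normal derivative (exterior minus interior), and its values on $\partial\mathbb B$. Thus
$$\mathcal L_\rho:\mathcal X\to C^\alpha(\overline\Omega)\times C^\alpha(\overline{\mathbb B}\setminus\Omega)\times C^{1,\alpha}(\partial\Omega)\times C^{2,\alpha}(\partial\mathbb B).$$
The coefficients are smooth functions of $D\Psi_\rho$ and $D^2\Psi_\rho$, and the jump involves only $D\Psi_\rho$. So $\mathcal L_\rho$ depends smoothly on $\rho$.

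The operator $\mathcal L_0$ is injective, since an element of its kernel is harmonic in $\mathbb B$ and vanishes on $\partial\mathbb B$. It is also surjective: solve the two Poisson equations with zero boundary values, correct the jump by a single layer, and correct the values on $\partial\mathbb B$ by a function harmonic in $\mathbb B$. Hence $\mathcal L_\rho^{-1}$ exists and depends smoothly on small $\rho$.

Let $n^\rho$ be the outer normal of $\Omega[\rho]$. The function $q=\partial_lU^{\Omega[\rho]}$ satisfies $\Delta q=n_l^\rho\,dS$. Therefore
$$q\circ\Psi_\rho=\mathcal L_\rho^{-1}\big(0,\,0,\,n_l^\rho\circ\Psi_\rho,\,q|_{\partial\mathbb B}\big),$$
because after composition with $\Psi_\rho^{-1}$ both sides have the same distributional Laplacian and the same boundary values. The data on the right are smooth in $\rho$. For the last entry this is seen from
$$q(x)=\int_\Omega\partial_l\kappa(x-\Psi_\rho(y))\det D\Psi_\rho(y)\,dy,\qquad x\in\partial\mathbb B.$$
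So $q\circ\Psi_\rho\in\mathcal X$ is smooth in $\rho$, which proves the claim.

For fixed $x\in V\setminus\overline\Omega$ we have $U^\lambda=U^\Omega$ near $x$, and so
$$\nabla\big(U^{\Omega[t\phi]}-U^\lambda\big)(\Psi_{t\phi}(x))=t\nabla S\phi(x)+o(t).$$
By the differentiability just proved, the $t$-derivative is continuous in $x$ up to $\partial\Omega$. Hence $D_\rho F(0,0)\phi=\partial_N^+S\phi$.

This operator is Fredholm of index zero by (F1). If it annihilates $\phi$, then $S\phi=0$ outside $\Omega$ by (U), and inside by the maximum principle, so $\phi=0$. The implicit function theorem now gives $\rho(h)$ with $F(\rho(h),h)=0$.

Assertion 1 follows by applying (U) to $U^{\Omega[\rho(h)]}-U^{\lambda+\nu}$. For assertion 2, note that $\phi=D\rho(0)h$ is determined by $\partial_N^+S\phi=\partial_Nh$, and that $S[P(a,\cdot)]=\kappa(\cdot-a)$ outside $\Omega$. ∎

**Notation.** Let $\Omega\in Q(\mu)$ be a body and let $K\subset\Omega$ be compact. Fix a collar $V$ missing $K\cup\operatorname{supp}\mu$. If $\nu$ is supported in $K$ and $U^\nu|_V$ is small in $C^6(V)$, Lemma 4 gives an analytic body
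$$\Omega\langle\nu\rangle:=\Omega[\rho(U^\nu|_V)]\in Q(\mu+\nu).$$
It is close to $\Omega$ and depends continuously on $U^\nu|_V$. In particular, it is defined for all measures on $K$ of sufficiently small total variation.

**Lemma 5.** *Let $G_1,\dots,G_m$ be smooth bodies, $I=\bigcap G_j$, $\mu\in C_c^\infty(I)$ and $f_0\in C_c^\infty(\mathbb R^d)$. Suppose that $U^{\mu+f_0}=U^{G_j}$ on $G_j^c$ for every $j$. Then there are a smooth function $f$ with $\operatorname{supp}f\subset\operatorname{supp}f_0$, arbitrarily $C^6$-close to $f_0$, and bodies $\Omega_j\in Q(\mu+f)$ arbitrarily close to $G_j$.*

*Proof.* Taking Laplacians shows that $f_0$ vanishes with all its derivatives on each $G_j^c$, and hence on $I^c$. Thus $f=\theta_\delta f_0$ satisfies $\|f-f_0\|_{C^6}=O(\delta^2)$.

Apply Lemma 4 to $G_j$ with $\lambda=\mu+f_0$ and $\nu=f-f_0$. The boundary moves by $O(\delta^2)$, whereas $\operatorname{supp}(\mu+f)$ has distance at least $\delta$ from $G_j^c$. So the support condition in Lemma 4 holds for small $\delta$. ∎

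**Lemma 6.** *Arbitrarily close to any smooth body $G$ there is a body $\Omega\in Q(\mu)$ with $0\le\mu\in C_c^\infty(\Omega)$.*

*Proof.* Extend $U^G|_{G^c}$ to a smooth function $W$, and put $f_0=-\Delta W$. Since $W-U^G$ has compact support, $W=U^{f_0}$. Lemma 5 gives a nearby body $\Omega\in Q(f)$.

Let $u=U^f-U^\Omega$ and $r=\operatorname{dist}(\cdot,\Omega^c)$. By (2), there is $r_0>0$ such that $u>0$ and $\Delta u=1$ on $\{0<r\le r_0\}$. Put $b=\min_{r=r_0}u$. Choose a smooth concave nondecreasing function $\psi$ with $\psi(t)=t$ for $t\le b/4$ and $\psi$ constant for $t\ge b/2$.

Set $w=\psi(u)$ where $r\le r_0$, and $w=\psi(b)$ elsewhere. In $\{0<r\le r_0\}$ we have $\Delta w=\psi'(u)+\psi''(u)|\nabla u|^2\le1$, with equality near $\partial\Omega$. Hence $\mu=\chi_\Omega-\Delta w$ is nonnegative and belongs to $C_c^\infty(\Omega)$. Finally, $U^\mu=U^\Omega+w$, and $w=0$ on $\Omega^c$. ∎

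## 4. Splitting a body with needles

**Proposition 7.** *Let $\Omega\in Q(\mu)$ be a body, with $\mu\in C_c^\infty(\Omega)$, and let $m\ge2$. Let $B$ be an open ball centred on $\partial\Omega$, so small that $B\cap\Omega$ is connected and $\overline B\cap\operatorname{supp}\mu=\emptyset$. There are open sets $Y_1,\dots,Y_m\Subset B$ with disjoint closures, and compact sets $L_j\subset Y_j$, with the following property.*

*For every $\eta>0$ there are bodies $\Omega_1,\dots,\Omega_m$, a smooth function $f$ and a smooth diffeomorphism $T$, with $f$ and $T$ supported in $L=\bigcup L_j$, such that:*

- **(a)** *$\Omega_j\in Q(\mu+f)$ for all $j$.*
- **(b)** *$\Omega_j=T(\Omega[\rho_j])$ with $\|\rho_j\|_{C^{2,\alpha}}<\eta$, and $|\Omega_j\triangle\Omega|<\eta$.*
- **(c)** *$Y_j\cap\partial\Omega_j\ne\emptyset$, and $\overline{Y_j}\cap\overline{\Omega_j}\subset\Omega_i$ for $i\ne j$.*
- **(d)** *$U^f=U^g$ off $L$, for some bounded $g$ supported in $L$ with $\|g\|_{L^1}<\eta$.*

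By (c), each $\Omega_j$ has a boundary point inside all the other bodies. In particular, the bodies are distinct.

*Proof.* **Step 1: the paths of the needles.** Choose distinct points $\xi_1,\dots,\xi_m\in B\cap\partial\Omega$. As $a\to\xi_i$ along the inner normal, $P(a,\xi_i)\to\infty$, while $P(a,\xi_j)\to0$ for $j\ne i$.

Choose disjoint sets $A_j\subset B\cap\Omega$, where $A_j$ consists of one point on the normal near each $\xi_i$ with $i\ne j$. Put $P_j=\sum_{a\in A_j}P(a,\cdot)$. If these points are close enough to the boundary, then $P_j(\xi_j)<P_i(\xi_j)$ for all $i\ne j$.

There are disjoint smooth arcs $\gamma_j\subset(B\cap\Omega)\cup\{\xi_j\}$ such that $\gamma_j$ contains $A_j$ and ends at $\xi_j$ with a segment of the normal. To obtain them, take short disjoint normal segments at the $\xi_j$ and mark $m-1$ points on each. Then apply (F3) in $B\cap\Omega$ to send the marked points to the sets $A_j$.

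Choose connected open neighbourhoods $Y_j\Subset B$ of $\gamma_j$ with disjoint closures, so thin that
$$P_j<P_i\quad\text{on }\overline{Y_j}\cap\partial\Omega\qquad(i\ne j).\tag{4}$$
Let $L_j\subset Y_j$ be a compact neighbourhood of $\gamma_j$. These choices do not depend on $\eta$.

**Step 2: the cavities.** For small $t>0$, let $C_j$ be the union of the open balls of volume $t$ centred at the points of $A_j$. These balls have disjoint closures and lie in a fixed compact subset of $\Omega\cap\operatorname{int}L_j$. Define
$$E_j=\Omega\Big\langle-\sum_{i\ne j}\chi_{C_i}\Big\rangle=\Omega[\rho_j^0].$$
The exterior potential of a ball is that of a point mass. So Lemma 4 gives, uniformly on $\partial\Omega$,
$$\rho_j^0=-t\sum_{i\ne j}P_i+o(t),\qquad \rho_i^0-\rho_j^0=t(P_i-P_j)+o(t).$$

For small $t$ all the $\rho_j^0$ are negative. By (4), $\rho_j^0<\rho_i^0$ on a fixed neighbourhood of $\overline{Y_j}\cap\partial\Omega$ in $\partial\Omega$. A point of $\overline{Y_j}\cap\overline{E_j}\setminus E_i$ would be within $O(t)$ of $\partial\Omega$. It would therefore project into that neighbourhood and satisfy $\rho_i^0\le s\le\rho_j^0$, which is impossible. Thus
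$$\overline{Y_j}\cap\overline{E_j}\subset E_i\qquad(i\ne j).$$

Choose $q_j=\xi_j+s_jN(\xi_j)$ with
$$\rho_j^0(\xi_j)<s_j<\min_{i\ne j}\rho_i^0(\xi_j).$$
For small $t$, this point lies on the terminal segment of $\gamma_j$. Delete the segment $(q_j,\xi_j]$ from $\gamma_j$, add $\overline{C_j}$, and call the result $\Gamma_j$. For small $t$ it is compact and connected, $|\Gamma_j\setminus C_j|=0$, and
$$\overline{C_j}\subset E_j,\qquad q_j\in\Gamma_j\setminus\overline{E_j},\qquad \Gamma_j\subset\operatorname{int}L_j\cap\bigcap_{i\ne j}E_i.\tag{5}$$
So $\Gamma_j$ joins the cavities to the exterior of $E_j$ while staying inside every other $E_i$.

Fix such a $t$. Choose a compact neighbourhood $K_j$ of $\Gamma_j$ inside the last open set in (5), and a closed ball $R_j$ about $q_j$ missing $\overline{E_j}$.

**Step 3: the needles and the exact correction.** Let $O_j$ be the open $\delta$-neighbourhood of $\Gamma_j$. It is connected, and $|O_j\setminus C_j|\to0$ as $\delta\to0$. Take $\delta$ so small that $\overline{O_j}\subset\operatorname{int}K_j$ and $|O_j|\le mt$. Put
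$$\mathcal E=\{e=(e_1,\dots,e_m)\in L^2(\mathbb R^d)^m:\ |e_j|\le\chi_{O_j\setminus C_j}\},$$
$$D_j(e)=E_j\Big\langle\sum_{i\ne j}e_i\Big\rangle.$$
The perturbation is supported in the compact set $\bigcup_{i\ne j}K_i\subset E_j$, which does not depend on $\delta$. Hence $D_j(e)$ is defined for small $\delta$, and it tends to $E_j$ as $\delta\to0$, uniformly in $e\in\mathcal E$. Fix $\delta$ so small that, for all $e\in\mathcal E$ and $i\ne j$,
$$\operatorname{supp}\mu\cup\overline{C_j}\cup K_i\subset D_j,\qquad R_j\cap\overline{D_j}=\emptyset,\qquad \overline{Y_j}\cap\overline{D_j}\subset D_i.\tag{6}$$

There is a smooth diffeomorphism $T_j$, compactly supported in $O_j$, with $T_j^{-1}(\overline{C_j})\subset R_j$. Indeed, (F3) gives a diffeomorphism sending $A_j$ into $O_j\cap\operatorname{int}R_j$. Precompose it with radial diffeomorphisms, supported in $O_j$, that shrink the balls of $C_j$ sufficiently towards their centres. Take the result as $T_j^{-1}$.

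Let $T=T_1\circ\dots\circ T_m$; it does not depend on $e$. For $i\ne j$, the map $T_i$ is supported in $D_j(e)$ and so preserves it. Therefore
$$G_j(e):=T(D_j(e))=T_j(D_j(e)).$$
This smooth body agrees with $D_j(e)$ off $O_j$. By (6), it misses $C_j$, whereas $D_j(e)$ contains $C_j$. It follows that
$$\Lambda(e)_j=\chi_{G_j(e)}-\chi_{D_j(e)}+\chi_{C_j}$$
defines a map $\Lambda:\mathcal E\to\mathcal E$.

The set $\mathcal E$ is convex and weakly compact. Suppose that $e^n\to e$ weakly in $\mathcal E$. For $i\ne j$, the potentials $U^{e_i^n}$ converge in $C^6$ on the collar of $E_j$, because that collar misses $K_i$. Hence $D_j(e^n)\to D_j(e)$, and $\Lambda(e^n)\to\Lambda(e)$ in norm. Thus $\Lambda$ is continuous and has compact image. By Schauder's theorem it has a fixed point $e$.

For this $e$ put
$$\nu_j=e_j-\chi_{C_j}=\chi_{G_j}-\chi_{D_j},\qquad \nu=\sum_j\nu_j.$$
By construction $D_j\in Q(\mu+\nu-\nu_j)$. Consequently
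$$U^{G_j}=U^{D_j}+U^{\nu_j}=U^{\mu+\nu}\quad\text{on }D_j^c.\tag{7}$$
For $i\ne j$, (6) gives $G_i\cup G_j=D_i\cup D_j$. So (7) already answers Problem A with smooth bodies.

**Step 4: a common source.** Choose $\zeta_j\in C_c^\infty(\operatorname{int}K_j)$ equal to $1$ near $\overline{O_j}$. By (F1) there is $W_j\in C^\infty(\mathbb R^d)$ equal to $U^{G_j}-U^\mu$ on $G_j^c$. Put
$$W=\Big(1-\sum_j\zeta_j\Big)U^\nu+\sum_j\zeta_jW_j,\qquad f_0=-\Delta W.$$
The function $W$ is smooth and equals $U^\nu$ off $\bigcup K_j$. Thus $f_0$ is smooth and supported in $L$, and $W=U^{f_0}$.

Let $x\notin G_j$. For $i\ne j$ we have $K_i\subset D_j\setminus O_j\subset G_j$, so $\zeta_i(x)=0$. If $\zeta_j(x)\ne1$, then $x\notin O_j$, so $x\notin D_j$, and (7) gives $U^\nu(x)=W_j(x)$. In all cases $W(x)=W_j(x)$. Hence
$$U^{\mu+f_0}=U^{G_j}\quad\text{on }G_j^c.$$
Lemma 5 now supplies $f$ and bodies $\Omega_j$ satisfying (a), arbitrarily close to $f_0$ and $G_j$.

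We choose first $t$, then $\delta$, and finally, with $T$ fixed, the accuracy in Lemma 5. The body $T^{-1}(\Omega_j)$ is then as close as we wish to $D_j$, which is as close as we wish to $\Omega$. Also $|G_j\triangle D_j|\le mt$. This gives (b).

Property (d) holds with $g=\nu+f-f_0$, since $\|\nu\|_{L^1}\le m^2t$.

Since $T$ preserves each $\overline{Y_j}$, the last inclusion in (6) passes to the $G_j$, and then to the $\Omega_j$. Finally, $Y_j$ meets both $\Omega$ and $\Omega^c$ in sets of positive measure. Once $|\Omega_j\triangle\Omega|$ is small, $Y_j$ meets both $\Omega_j$ and $\Omega_j^c$. Being connected, it meets $\partial\Omega_j$. This proves (c). ∎

## 5. Positive weights: proof of Theorem 1

The source $\mu+f$ may change sign. We replace it by a positive measure using minima of potentials, a device familiar from partial balayage [Gu].

**Lemma 8.** *In Proposition 7, suppose also that $\mu\ge0$ and that $u=U^\mu-U^\Omega$ is positive on $\overline B\cap\Omega$. For small $\eta$ there is a positive measure $\lambda$ such that $\Omega_j\in Q(\lambda)$ for all $j$.*

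*Proof.* Choose open sets $X_j$ with $L_j\subset X_j\Subset Y_j$. Choose a small $b>0$ and smooth functions $\beta_j\ge0$ with
$$\beta_j=0\text{ on }\overline{X_j},\qquad \beta_j=b\text{ off }Y_j,\qquad \Delta\beta_j\le1.$$
These choices do not depend on $\eta$. Put $I=\bigcap\Omega_j$ and $u_j=U^{\mu+f}-U^{\Omega_j}$. We claim that, for small $\eta$,
$$u_j\le\beta_j\ \text{ on }\partial I,\qquad u_j>0\ \text{ on }\partial X_j\cap\Omega_j.\tag{8}$$

By (b), $U^{\Omega_j}\to U^\Omega$ locally uniformly as $\eta\to0$. Let $x\in\partial I$, so that $x\in\overline{\Omega_j}$ and $x\notin\Omega_i$ for some $i$. If $x\in Y_j$, then (c) forces $i=j$, and $u_j(x)=0$. If $x\notin Y_j$, then
$$u_j(x)=U^{\Omega_i}(x)-U^{\Omega_j}(x)\le b$$
for small $\eta$, uniformly in $x$. This proves the first inequality.

For the second, take a fixed compact neighbourhood of $\partial X_j$ missing $L\cup\operatorname{supp}\mu$. On it, $u_j\to u$ uniformly by (d), and $\Omega_j$ coincides with $\Omega[\rho_j]$. So (2) applies to $u_j$ on $\partial X_j$ with constants independent of $\eta$. Thus $u_j>0$ at all points of $\partial X_j\cap\Omega_j$ within some fixed distance of $\partial\Omega_j$. For small $\eta$, the remaining points lie in a fixed compact subset of $\overline B\cap\Omega$, where $u$ has a positive minimum. This proves (8).

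Fix such an $\eta$, and put $v=\max_j(u_j-\beta_j)$. The function
$$U^{\mu+f}-v=\min_j\big(U^{\Omega_j}+\beta_j\big)$$
is superharmonic in $I$, and $v\le0$ on $\partial I$. For small $r>0$ let
$$Z=\bigcup_j\{x\in X_j:\operatorname{dist}(x,\Omega_j^c)>r\}.$$
By (c), $\overline Z\subset I$. If $r$ is small enough, then $\operatorname{supp}f\subset Z$, and (2) and (8) give $v>0$ on $\partial Z$. Choose $0<\tau<\min_{\partial Z}v$ and define
$$w=\begin{cases}v-\tau&\text{on }Z,\\ \max(v-\tau,0)&\text{on }I\setminus Z,\\ 0&\text{on }I^c.\end{cases}$$
This function is continuous and has compact support in $I$.

The function $U^{\mu+f}-w$ is superharmonic on $\mathbb R^d$. Near $\overline Z$ it equals $U^{\mu+f}-v+\tau$. Near $I^c$ it equals $U^{\mu+f}$, which is superharmonic off $\operatorname{supp}f$. In $I\setminus\overline Z$ it is the minimum of these two superharmonic functions.

Hence $\lambda=\mu+f+\Delta w$ is a positive measure with compact support in $I$. Its potential $U^{\mu+f}-w$ equals $U^{\Omega_j}$ on $\Omega_j^c$. ∎

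*Proof of Theorem 1.* By Lemma 6, after an arbitrarily small deformation we may assume that $\Omega\in Q(\mu)$ with $0\le\mu\in C_c^\infty(\Omega)$. Take a ball $B$ as in Proposition 7, of diameter less than $\varepsilon/2$. By (2), we may take it so small that Lemma 8 applies. We obtain bodies $\Omega_j\in Q(\lambda)$ satisfying (b) and (c), with $\lambda\ge0$.

Let $K\subset\bigcap\Omega_j$ be a compact neighbourhood of $\operatorname{supp}\lambda$. The measure $\lambda$ is a weak-$*$ limit of measures $\lambda'=c\sum_{k=1}^n\delta_{x_k}$, with distinct $x_k\in K$ and $nc=\lambda(K)$. Along such a sequence, $U^{\lambda'-\lambda}\to0$ in $C^6$ on collars missing $K$. Replace each $\Omega_j$ by
$$\Omega_j\langle\lambda'-\lambda\rangle\in Q(\lambda'),$$
with $\lambda'$ so close to $\lambda$ that (b) and (c) persist.

The new bodies are analytic, and they are distinct by (c). They satisfy the quadrature identity by (3). For small $\eta$, the diffeomorphism $T\circ\Psi_{\rho_j}$, composed with the initial deformation, moves points by less than $\varepsilon$. The same $T$ serves for every $j$. So by (1), the union and the intersection of a subfamily are $T\circ\Psi_{\max\rho_j}(\Omega)$ and $T\circ\Psi_{\min\rho_j}(\Omega)$. ∎

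## 6. Polynomials: proof of Theorem 2

Take the bodies $\Omega_j\in Q(\lambda)$ just constructed, with $\Omega=\mathbb D$ and $\lambda=c\sum\delta_{x_k}$. They are Jordan domains, and their intersection $I$ is connected. Choose a connected open set $J\Subset I$ containing the nodes, and collars $V_j$ of $\Omega_j$ missing $\overline J$. Regard potentials, by restriction, as elements of $\mathcal Z=\prod_jC^6(V_j)$.

We use Runge's pole-pushing argument. Let $a\in J$, and suppose that $\ell\in\mathcal Z^*$ annihilates all derivatives of $\kappa(\cdot-a)$, including the function itself. Then $y\mapsto\ell(\kappa(\cdot-y))$ is harmonic in $J$ and vanishes to infinite order at $a$. It therefore vanishes on $J$, and $\ell(U^\lambda)=0$.

By the Hahn–Banach theorem, there are distributions $\lambda_a=p(\partial)\delta_a$, with $p$ a real polynomial, for which $U^{\lambda_a-\lambda}$ is arbitrarily small in $\mathcal Z$. The domains
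$$\Omega_j'=\Omega_j\langle\lambda_a-\lambda\rangle\in Q(\lambda_a)$$
are then distinct analytic Jordan domains. Translate $a$ to $0$. By (3),
$$\int_{\Omega_j'}h\,dA=\sum_{k=0}^{n-1}c_kh^{(k)}(0)\tag{9}$$
for integrable holomorphic $h$, where $n$ and the $c_k$ do not depend on $j$ and $c_{n-1}\ne0$. In particular, the moments agree.

Let $\varphi_j(z)=\sum_{k\ge1}b_kz^k$, with $b_1>0$, be the Riemann map onto $\Omega_j'$. It extends univalently across the unit circle because the boundary is analytic. Define $h$ by $h(\varphi_j(z))\varphi_j'(z)=z^k$. Then $h$ vanishes to exact order $k$ at $0$, and
$$\int_{\Omega_j'}h\,dA=\int_{\mathbb D}z^k\,\overline{\varphi_j'(z)}\,dA=\pi\,\overline{b_{k+1}}.$$
By (9), $b_{k+1}=0$ for $k\ge n$, and $b_n\ne0$. So every $\varphi_j$ is a polynomial of degree $n$.

Now let $m=2$, and let $\operatorname{rad}(G,a)$ denote the conformal radius of $G$ at $a$. It tends to zero as $a\to\partial G$. By (c), each of $\Omega_1,\Omega_2$ has a boundary point inside the other. So there is a path $a(t)$ in $I$, $0\le t\le1$, at whose ends
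$$\operatorname{rad}(\Omega_1,a(t))-\operatorname{rad}(\Omega_2,a(t))$$
has opposite signs. Choose $J$ to contain this path.

A polynomial $p$ that gives a required accuracy at $a(t_0)$ also does so for nearby $t$. A finite partition of unity on $[0,1]$ therefore gives a continuous family $\lambda_t=p_t(\partial)\delta_{a(t)}$ with $U^{\lambda_t-\lambda}$ uniformly small in $\mathcal Z$. By Carathéodory's kernel theorem, the difference of the conformal radii of the two domains $\Omega_j\langle\lambda_t-\lambda\rangle$ at $a(t)$ is continuous in $t$ and still changes sign. Use a value of $t$ at which it vanishes. ∎

## 7. A binary tree of needles: proof of Theorem 3

List the finite binary words as $\omega_0=\emptyset,\omega_1,\dots$ in order of nondecreasing length. Let $\mathcal W_0=\{\emptyset\}$, and obtain $\mathcal W_{n+1}$ from $\mathcal W_n$ by replacing $\omega_n$ with $\omega_n0$ and $\omega_n1$. Each $\sigma\in\{0,1\}^{\mathbb N}$ has exactly one initial word $\sigma[n]$ in $\mathcal W_n$.

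**The induction.** At stage $n$ we shall have $\mu_n\in C_c^\infty(\mathbb R^d)$ and, for each $\omega\in\mathcal W_n$, a body $\Omega_{n,\omega}\in Q(\mu_n)$ and an open ball $B_\omega$. These balls have disjoint closures, and
$$B_\omega\cap\partial\Omega_{n,\omega}\ne\emptyset,\qquad M_{n,\omega}:=\operatorname{supp}\mu_n\cup\bigcup_{\omega'\in\mathcal W_n\setminus\{\omega\}}\overline{B_{\omega'}}\ \subset\ \Omega_{n,\omega}.\tag{10}$$
Lemma 6 gives stage $0$. We write $\Omega_{n,\sigma}$ for $\Omega_{n,\sigma[n]}$.

Suppose that stage $n$ is given, together with a number $\varepsilon_n>0$ specified below. Let $\omega=\omega_n$. Apply Proposition 7, with $m=2$, to $\Omega_{n,\omega}$ in a ball $B_n^*\Subset B_\omega$ of diameter less than $\varepsilon_n$. This gives a function $f_n$ and the bodies $\Omega_{n+1,\omega0}$ and $\Omega_{n+1,\omega1}$. Put $\mu_{n+1}=\mu_n+f_n$.

For the other words $\omega'\in\mathcal W_n$ put $\Omega_{n+1,\omega'}=\Omega_{n,\omega'}\langle f_n\rangle$. Since $\overline{B_\omega}\subset\Omega_{n,\omega'}$, property (d) shows that this body is defined and is close to $\Omega_{n,\omega'}$ when $\eta$ is small.

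By (c), there are balls $B_{\omega0},B_{\omega1}\Subset B_n^*$ with disjoint closures, each centred on the boundary of its own body and with closure inside the sibling body. For small $\eta$, (10) holds at stage $n+1$. By (d) and (b), we can also ensure that
$$|U^{f_n}|\le2^{-n}\quad\text{on }\{|x|\le n\}\setminus B_n^*,\tag{11}$$
$$\Omega_{n+1,\sigma}=T_{n,\sigma}\circ\Phi_{n,\sigma}(\Omega_{n,\sigma}),\qquad \|\Phi_{n,\sigma}-\mathrm{id}\|_{C^{2,\alpha}}<\varepsilon_n.\tag{12}$$
Here $T_{n,\sigma}$ is supported in $B_n^*$ if $\sigma[n]=\omega_n$, and is the identity otherwise. The map in (12) moves points by less than $2\varepsilon_n$.

Let $H_{n,\sigma}$ be the composition of the maps (12) from stage $0$ to stage $n$. For each $n$ there are only finitely many such maps. Choose $\varepsilon_n$ (at most $\varepsilon_{n-1}/2$ if $n\ge1$) so small that:

- $4\varepsilon_n<\operatorname{dist}(M_{n,\omega},\Omega_{n,\omega}^c)$ for every $\omega\in\mathcal W_n$;
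- $|H_{n,\sigma}^{-1}(x)-H_{n,\sigma}^{-1}(y)|\le2^{-n}$ for every $\sigma$ whenever $|x-y|\le2\varepsilon_n$.

**The limit domains.** Both $H_{n,\sigma}$ and $H_{n,\sigma}^{-1}$ converge uniformly, so $H_\sigma=\lim H_{n,\sigma}$ is a homeomorphism of $\mathbb R^d$. Put $\Omega_\sigma=H_\sigma(\Omega_{0,\emptyset})$. This domain is solid. Since $H_\sigma\circ H_{n,\sigma}^{-1}$ moves points by at most $4\varepsilon_n$,
$$M_{n,\sigma[n]}\subset\Omega_\sigma\quad\text{for all }n.\tag{13}$$
The balls $\overline{B_{\sigma[n]}}$ shrink to a point $p_\sigma$. By (10), $p_\sigma\in\partial\Omega_\sigma$. By (13), $p_\sigma\in\Omega_\tau$ whenever $\tau\ne\sigma$. So the domains are distinct.

Fix $r>0$, and take $n$ large, with $B_{\sigma[n]}\subset B(p_\sigma,r)$ and $4\varepsilon_n<r$. We have $\|g\circ\Phi\|_{C^{2,\alpha}}\le C\|g\|_{C^{2,\alpha}}$ whenever $\|\Phi-\mathrm{id}\|_{C^{2,\alpha}}\le1$. Hence, for large $n$, the compositions $\Phi_{k,\sigma}\circ\dots\circ\Phi_{n,\sigma}$ converge in $C^{2,\alpha}$, as $k\to\infty$, to a diffeomorphism $\Phi$ close to the identity.

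Points outside $B(p_\sigma,2r)$ at stage $n$ never reach the supports of the maps $T_{k,\sigma}$, $k\ge n$. Thus $\Omega_\sigma$ coincides with $\Phi(\Omega_{n,\sigma})$ outside $B(p_\sigma,3r)$. It follows that $\partial\Omega_\sigma\setminus\{p_\sigma\}$ is $C^{2,\alpha}$, and in particular that $|\partial\Omega_\sigma|=0$. Therefore $\chi_{\Omega_{k,\sigma}}\to\chi_{\Omega_\sigma}$ almost everywhere, and $U^{\Omega_{k,\sigma}}\to U^{\Omega_\sigma}$ locally uniformly.

**The potentials.** Let $x\notin\Omega_\sigma$ with $x\ne p_\sigma$. Choose $n$ with $x\notin\overline{B_{\sigma[n]}}$. By (13), a small ball about $x$ misses $\operatorname{supp}\mu_n$ and all the balls $B_\omega$, $\omega\in\mathcal W_n$. It therefore misses $B_k^*$ for all $k\ge n$. By (11), $U^{\mu_k}$ converges uniformly on this ball to a harmonic function $W$.

Any point of the ball outside $\overline{\Omega_\sigma}$ lies outside $\Omega_{k,\sigma}$ for large $k$, so $U^{\Omega_\sigma}=W$ at such points. By continuity,
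$$U^{\Omega_\sigma}(x)=\lim_{k\to\infty}U^{\mu_k}(x)\qquad\text{for all }x\in\Omega_\sigma^c\setminus\{p_\sigma\}.$$
If $\sigma\ne\tau$, both $p_\sigma$ and $p_\tau$ belong to $\Omega_\sigma\cup\Omega_\tau$. Hence $U^{\Omega_\sigma}=U^{\Omega_\tau}$ everywhere outside that union.

Finally, let $x\in\partial\Omega_\sigma\setminus\{p_\sigma\}$. Near $x$, the function $u=W-U^{\Omega_\sigma}$ satisfies $\Delta u=1$ in $\Omega_\sigma$ and $u=|\nabla u|=0$ on the boundary. Schauder estimates and (F2) show that the boundary is real-analytic near $x$. ∎
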